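\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bo}{\mathfrak b}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
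\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title{The Nekrasov--Rosly--Shatashvili Conjecture\\ in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conformal block form of the Nekrasov--Rosly--Shatashvili conjecture for every simple Lie algebra $\g$, in every genus and channel: the classical limit of a conformal block of $\Wcal(\g)$ is the generating function of the variety of $\g$-opers. The limit is taken coefficient by coefficient in the sewing parameters, and the limiting series is shown to converge. In higher rank both sides depend on choices for each pair of pants, and we construct three-point blocks matching any admissible choice of Darboux coordinates. For the blocks of linear and circular $SU(N)$ quivers, no choice of three-point block is needed.

The main tool is the expansion of the quantum M{\o}ller operator in acyclic graphs, due to Hawkins and Rejzner. We use it to solve the Ward identities of a nonlinear chiral algebra.
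\end{abstract}
\tableofcontents

\section{Introduction}
Computing the monodromy of a linear differential equation on a Riemann surface is one of the oldest transcendental problems in analysis. For a simple Lie algebra $\g$, the natural class of equations is that of \emph{opers} \cite{DS,BD}. Their monodromies form a Lagrangian submanifold of the character variety, so in Darboux coordinates the whole answer is encoded in a single generating function.

Nekrasov, Rosly and Shatashvili \cite{NRS} conjectured that this function is the effective twisted superpotential \cite{NS} of a four-dimensional gauge theory. In the language of the AGT correspondence \cite{AGT,Wyl}, it should be the classical limit of a conformal block. This includes Zamolodchikov's earlier prediction \cite{Zam,LN} that blocks exponentiate and that derivatives with respect to the moduli are accessory parameters. It further predicts that derivatives with respect to the internal momenta give the remaining half of the monodromy.

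There are two established lines of attack. For $\mathfrak{sl}_2$, the case treated in \cite{NRS}, one inserts a degenerate field and takes the limit of its braiding; see \cite{Tes,GT}. Exponentiation of Virasoro blocks as formal series was derived in \cite{BDK} and extended to all genera by Gerbershagen and Hollweck \cite{GH}. Analytic results for the torus and the four-punctured sphere are in \cite{DGP,Men}. The second line starts from instanton sums. In this way Jeong and Nekrasov \cite{JN} obtained the conjecture for $SU(2)$ and $SU(3)$ on the four-punctured sphere, following the low-order checks of Hollands and Kidwai \cite{HK}. These $SU(3)$ results require two of the punctures to be minimal.

Why is the general case harder? The Virasoro algebra is replaced by the $\Wcal$-algebra of $\g$, whose commutation relations are nonlinear. Three-point blocks form an infinite-dimensional space \cite{BW}, just as flat connections on a pair of pants acquire moduli. For three generic punctures, no instanton sum is available. Coman, Pomoni and Teschner \cite{CPT} proposed that bases of three-point blocks correspond to coordinates on the character variety of a pair of pants. A proof of the conjecture has to include a classical version of this correspondence.

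Our method comes from perturbative algebraic quantum field theory. Hawkins and Rejzner \cite[Sections 5.3 and 6.4]{HR} observed that the \emph{inverse} of the quantum M{\o}ller operator is a simple exponential. The operator itself is then an alternating sum over graphs without directed cycles, and the power of $\hbar$ can be read off from each graph. (Such graphs also occur in Gammelgaard's formula \cite{Gam}.) We show that the map taking a three-point block to its values on ordered monomials has the same exponential form. Inverting it controls the classical limit without any explicit knowledge of the commutation relations.

The outcome is stated in Theorems~\ref{thm:exp}, \ref{thm:NRS} and \ref{thm:minimal}. The first is exponentiation for every $\g$ and every sewing graph. The second is the conjecture for generic punctures, and the third is the conjecture for linear and circular $SU(N)$ quivers of any rank and length. As in \cite{NS}, the classical limit is taken in each coefficient of the sewing expansion.

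Section~2 fixes the objects. In Section~3 we express the generating function of opers as a critical value. Section~4 develops the M{\o}ller operator, and Section~5 applies it to conformal blocks. Minimal punctures are treated in Section~6.

\section{Kinematical structure}
Let $\g=\n_-\oplus\h\oplus\n_+$ be a simple complex Lie algebra of rank $\ell$, with $\bo=\h\oplus\n_+$. Let $G$ be the adjoint group and $N_\pm=\exp\n_\pm$. The invariant form $(\cdot,\cdot)$, for which long roots have square length $2$, identifies $\h$ with $\h^*$. We write $\rho$ and $\rho^\vee$ for the Weyl vector and covector, and $p$ for the sum of the negative simple root vectors. The degrees of $\g$ are $2=d_1\le\dots\le d_\ell=d$, and
\[
k\doteq\sum_j(d_j-2)=\dim\n_+-\ell\,.
\]

\subsection{Sewing}
Fix a connected trivalent graph $\Gamma$, possibly with legs. To each vertex $\sigma$ attach a Riemann sphere. To each half-edge $i$ at $\sigma$ attach a puncture $P_i$ and a M\"obius coordinate $z_i=e^{s_i}$ vanishing there. Each edge is written as an ordered pair $e=(i,\bar\imath)$.
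\begin{df}
For small $q_e\ne0$, the surface $\Sigma_q$ is obtained by the identifications $s_i+s_{\bar\imath}=\log q_e$. The branches of the logarithms give it a marking.
\end{df}
We may rescale the $z_i$ when convenient, since this only rescales the $q_e$. Each half-edge carries an \emph{exponent} $a_i\in\h$, with $a_e\doteq a_i=-a_{\bar\imath}$ on edges. We always assume
\be\label{nonres}
\alpha(a_i)\notin\ZZ\quad\text{for every root }\alpha\,.
\ee

\subsection{Opers and Miura fields}
In a coordinate $z$, an \emph{oper} is an $N_+$-gauge class of connections $\partial_z+p+b(z)$, with $b$ holomorphic and $\bo$-valued. A change of coordinate is compensated by $\rho^\vee$ of the Jacobian. The gauge action is free, and its differential invariants are freely generated by $w^1,\dots,w^\ell$ of weights $d_j$ \cite{DS,FBZ}. We choose these to transform as $d_j$-differentials under M\"obius maps. An oper on $\Sigma_q$ is then a tuple of holomorphic differentials. On an annulus we expand $w^j=\sum_m w^j_mz^{-m-d_j}$.

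\begin{df}
A \emph{Miura field} on an annulus is a holomorphic $\h$-valued function
\[
\varphi=a+\sum_{m\ne0}h_mz^{-m}\,.
\]
It defines the oper $\partial_s+p+\varphi$, where $z=e^s$. For $m>0$ we put $u_m\doteq h_{-m}$ and $y_m\doteq h_m/m$.
\end{df}
In the coordinate $z$ this oper is $\partial_z+p+h$, with $h=(\varphi+\rho^\vee)/z$. We normalize $w^1=\frac12(h,h)+(\rho^\vee,\partial_zh)$. An oper has a \emph{regular singularity with exponent $a$} at $z=0$ if its coefficients $w^j_m$, $m\ge0$, are those of the constant Miura field $a$.

\begin{lemma}\label{lem:K}
Let $K_a(m):\h\to\CC^\ell$ be the derivative of $h_m\mapsto(w^j_m)_j$ at $\varphi=a$. Its determinant is a nonzero constant times $\prod_{\alpha>0}(\alpha(a)-m)$. The $j$'th column of its inverse is $O(|m|^{1-d_j})$.
\end{lemma}
\begin{proof}
Each term of $z^{d_j}w^j$ contains at most $d_j$ factors of $\varphi$ and $\partial_s$ in total. So row $j$ is polynomial of degree at most $d_j-1$ in $(a,m)$, and the determinant has degree at most $\dim\n_+$.

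Now allow $m$ to be complex. A variation proportional to $e^{-ms}$ is in the kernel precisely when it is an infinitesimal gauge transformation. Hence the kernel is nonzero if and only if
\[
\ad p+\ad a-m:\n_+\to\bo/\h
\]
is singular. This map is triangular by height, with diagonal entries $\alpha(a)-m$. The determinant thus vanishes on exactly these $\dim\n_+$ hyperplanes, which proves the formula. Cramer's rule gives the estimate.
\end{proof}

\subsection{$\Wcal$-algebras and conformal blocks}
We work over $\Bbbk=\CC((\hbar))$. Let $h(z)=\sum h_mz^{-m-1}$ be an $\h$-valued Heisenberg field, with $[h^b_m,h^c_n]=\hbar\,m\,\delta^{bc}\delta_{m+n,0}$ in an orthonormal basis.

We use the free field realization of Feigin and Frenkel \cite{FF}, \cite[Chapters 15--16]{FBZ}. The principal $\Wcal$-algebra $\Wcal$ of $\g$, at shifted level $1/\hbar$, is freely generated by fields $W^j$ of weights $d_j$. These are normally ordered differential polynomials in $h$, with coefficients in $\CC[[\hbar]]$, and they reduce to the $w^j$ at $\hbar=0$. The stress tensor is $W^1/\hbar$, where
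\[
W^1=\tfrac12{:}(h,h){:}+(\rho_\hbar,\partial h)\,,\qquad \rho_\hbar\doteq\rho^\vee-\hbar\rho\,.
\]
By subtracting total derivatives we take the $W^j$ to be quasi-primary. This introduces no poles in $\hbar$.

The Fock module $F_a$ is the polynomial ring $\Bbbk[u]$, with
\[
h_{-m}=u_m\,,\qquad h_m=\hbar\,m\,\partial/\partial u_m\quad(m>0)\,,\qquad h_0=a+\rho_\hbar\,.
\]
Its contragredient is $F_{-a}$, under the pairing that transposes $h_m$ to $-h_{-m}$ for $m\neq0$.

\begin{df}
For a sphere with punctures $P_1,P_2,P_3$, let $F=F_{a_1}\otimes F_{a_2}\otimes F_{a_3}$. If $\phi$ is a rational $(1-d_j)$-differential with no poles outside the punctures, set
\[
W^j[\phi]\doteq\sum_i\Res_{P_i}\phi\,W^j_i\,,
\]
where $W^j_i$ acts on the $i$'th factor. A \emph{three-point block} is a linear functional $\xi$ on $F$ satisfying the \emph{Ward identities} $\xi\circ W^j[\phi]=0$.
\end{df}
\begin{df}
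Given three-point blocks $\xi_\sigma$ with $\xi_\sigma(1)=1$, the \emph{conformal block} of $\Gamma$ is
\be\label{block}
Z(q)\doteq\Bigl(\bigotimes_\sigma\xi_\sigma\Bigr)\exp\Bigl(-\frac1\hbar\sum_{e=(i,\bar\imath)}\sum_{m>0}\frac{q_e^m}{m}(u_{i,m},u_{\bar\imath,m})\Bigr)\in\Bbbk[[q]]\,.
\ee
\end{df}
The exponential is the sum over dual bases of $F_{a_e}$ and $F_{-a_e}$, graded by level, and the legs carry highest weight vectors. By Remark~\ref{rem:verma} below, this is the usual definition by inverse Gram matrices. We have omitted the usual leading power of $q_e$, which is $q_e^{(a_e,a_e)/2\hbar}$ up to a factor independent of $a_e$.

\section{Classical theory}
\subsection{Darboux coordinates}
We use the extended moduli space of \cite{Jef}, in its complex form. A point of $X_\sigma$ is the class of a flat $G$-connection on the punctured sphere $\sigma$, together with exponents $a_i$ and flat frames $\Psi_i(s_i)$ near the punctures such that
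\[
\Psi_i(s_i+2\pi\ii)=\Psi_i(s_i)\,e^{-2\pi\ii a_i}\,.
\]
Represent it by a smooth connection $A$ for which $A=a_i\,ds_i$ and $\Psi_i=e^{-a_is_i}$ near $P_i$. The Atiyah--Bott--Goldman form
\be\label{ABG}
\Omega(\delta_1,\delta_2)=\frac1{2\pi\ii}\int(\delta_1A\wedge\delta_2A)
\ee
makes $X_\sigma$ a symplectic manifold of dimension $6\ell+2k$. The $a_i$ are moment maps for the changes of frame $\Psi_i\mapsto\Psi_ie^c$, $c\in\h$.

On each sphere fix a \emph{base oper} with regular singularities, the exponents being opposite across edges. The opers on $\sigma$ with given exponents form an affine space of dimension $k$.
\begin{df}\label{df:chart}
A \emph{chart} for $\sigma$ is a system of holomorphic coordinates $(a_i,\tau_i,\nu,\nu^*)$ on $X_\sigma$ near the base oper, with $\nu,\nu^*\in\CC^k$, such that
\[
\Omega=\sum_i(da_i\wedge d\tau_i)+d\nu\wedge d\nu^*
\]
and such that $\nu$ restricts to local coordinates on the opers with fixed exponents.
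\end{df}
The change $\Psi_i\mapsto\Psi_ie^c$ adds $c$ to $\tau_i$ and fixes the other coordinates. We use this to extend the chart to all frames, so the $\tau_i$ are multivalued in the way that logarithms are.

\begin{lemma}
Charts exist at every base oper.
\end{lemma}
\begin{proof}
Near a puncture the oper has the form $\nabla=\partial_s+p+b(z)$, with $b$ holomorphic at $0$. This extends the adjoint bundle to the sphere. It is filtered, and a root of height $n$ contributes $\mathcal O(n)$.

Let $\delta b$ be a variation of the oper with fixed exponents, and suppose that $\nabla Y=\delta b$ on the punctured sphere. By \eqref{nonres}, $Y$ extends holomorphically over the punctures. Its image in $\g/\bo$ is a section of an extension of negative line bundles, so $Y$ is $\bo$-valued. The height $-1$ part of the equation then makes it $\n_+$-valued. Thus $\delta b$ is a trivial variation. If $\delta b=0$, then $Y=0$, because $\ad p$ is injective on $\n_+$.

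So the opers are immersed in the character variety, and the changes of frame act locally freely. The commuting functions $a_i$ are therefore independent, and can be completed to Darboux coordinates. A linear symplectic change of $(\nu,\nu^*)$ achieves the last condition.
\end{proof}

Now take a flat connection on $\Sigma_q$, with fixed exponents on the legs, whose restrictions lie in the charts. On each tube use one frame for both sides, and define the \emph{twist}
\[
\tau_e\doteq\tau_i-\tau_{\bar\imath}-\pi\ii\rho^\vee\,.
\]
This does not depend on the frame. Since \eqref{ABG} is additive under gluing, $(a_e,\tau_e,\nu_\sigma,\nu^*_\sigma)$ are Darboux coordinates on the character variety of the marked surface. They do not depend on $q$. For $\mathfrak{sl}_2$ we have $k=0$, and these are coordinates of complex Fenchel--Nielsen type, as in \cite{NRS}.

\subsection{Opers on a pair of pants}
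Given a Miura field, there is a unique holomorphic $N_-$-valued gauge transformation from $\partial_s+p+\varphi$ to $\partial_s+\varphi$. Indeed, at each height one must invert operators $\partial_s-\alpha(\varphi)$ on single-valued functions, which is possible by \eqref{nonres}.
\begin{df}
The \emph{Miura frame} is given in this abelian gauge by
\[
\Psi=e^{-as-\theta}\,,\qquad\theta\doteq-\sum_{m\ne0}\frac{h_m}{m}z^{-m}\,.
\]
\end{df}
The next lemma is a version with boundary of the familiar argument that opers are Lagrangian. A dot denotes summation over all indices.
\begin{lemma}\label{lem:isotropic}
Consider a holomorphic family of opers on the complement of three discs about the $P_i$, given by Miura fields on annuli around the discs. Map it to $X_\sigma$ using the Miura frames. Then the pullback of $\Omega$ is $d(u\cdot dy)$.
\end{lemma}
\begin{proof}
Away from the annuli use an oper gauge. There $\delta A$ has type $(1,0)$, so it contributes nothing to \eqref{ABG}. On an annulus, pass to the coordinate $s$. The gauge transformation needed for this is constant in the family. Moving towards the puncture, we now switch on three further gauge transformations, using cutoffs in three successive subannuli.

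The first is $N_+$-valued and leads to $\partial_s+p+\varphi$. While it is being switched on, $\delta A$ is $\bo$-valued and its $(0,1)$-part is $\n_+$-valued. As $(\bo,\n_+)=0$, the integrand vanishes. The second is $N_-$-valued and leads to $\partial_s+\varphi$. The integrand vanishes for the same reason, with the opposite Borel subalgebra.

In the third subannulus take $A=a\,ds+d(\chi\theta)$, with $\chi=1$ on the outer boundary and $\chi=0$ on the inner one. This produces the required gauge and frame. Since $\theta$ has no constant term, Stokes' theorem leaves
\[
\frac1{2\pi\ii}\oint(\delta_1\theta,d\delta_2\theta)=-\sum_{m\ne0}\frac{(\delta_1h_m,\delta_2h_{-m})}m=\sum_{m>0}(du_m\wedge dy_m)(\delta_1,\delta_2)\,.\qedhere
\]
\end{proof}

Let $\Bcal^r$ be the Banach algebra of series $\sum b_mz^{-m}$ with $\sum(1+|m|)^r2^{|m|}|b_m|<\infty$. These are holomorphic on $\frac12<|z|<2$. Miura fields, and their parts $y$ and $u$, will be measured in $\h\otimes\Bcal^d$. The map $\varphi\mapsto z^{d_j}w^j$ is a continuous polynomial map into $\Bcal^{d+1-d_j}$.

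\begin{prop}\label{prop:pants}
After rescaling the $z_i$, there is a holomorphic family of opers on $\{|z_i|>\frac12\}$, parametrized by small $y$ and by $(a,\nu)$ near their base values, with these properties:
\begin{itemize}
\item On the three annuli it is given by Miura fields with the prescribed $a_i$ and $y_i$.
\item Its monodromy has the prescribed $\nu$.
\item At $y=0$ it consists of the opers with regular singularities near the base oper.
\end{itemize}
There are holomorphic functions $S^\circ_\sigma(a,\nu)$ and $S_\sigma(y;a,\nu)$, with $S_\sigma(0;a,\nu)=0$, such that in the Miura frames
\be\label{dS}
d(S_\sigma^\circ+S_\sigma)=u\cdot dy+\tau\cdot da+\nu^*\cdot d\nu\,.
\ee
\end{prop}
\begin{proof}
A rational $d_j$-differential with poles at the punctures is freely and uniquely specified by its coefficients $w^j_{i,m}$, $m\ge0$, together with $w^j_{1,-m}$, $1\le m\le d_j-2$. Denote the latter collectively by $\eta\in\CC^k$. For $m\ge d_j$, the differential dual to $w^j_{i,m}$ is simply $z_i^{-m-d_j}dz_i^{d_j}$. So the remaining coefficients are given by linear relations
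\be\label{classWard}
w^j_{i,-n}=\sum_{i',\,m\ge0}c^{j}_{in,i'm}\,w^j_{i',m}+c^j_{in}\cdot\eta\qquad(n\ge1)\,.
\ee
Cauchy's estimates give $|c^j_{in,i'm}|\le C^{n+m}$ and $|c^j_{in}|\le C^n$. The same description applies to infinite polar parts that converge outside small discs.

Substitute $h_m=t^m\hat h_m$ for $m\neq0$, so that $w_m=t^m\hat w_m$. Then \eqref{classWard} becomes
\[
\hat w_{<0}=t\,M(t)(\hat w_{\ge0},\eta)\,,
\]
where $M(t)$ is a bounded operator, holomorphic near $t=0$. Add the equation that prescribes $\nu$. Monodromy can be computed along fixed loops, on which the oper is determined by $(\hat w_0,\eta)$ up to $O(t)$. So this equation is holomorphic at $t=0$ as well.

At $t=0$, the constant Miura fields and the base value of $\eta$ give a solution. The derivative there with respect to $(\hat u,\eta)$ consists of the maps $K_{a_i}(-n)$ and $\partial\nu/\partial\eta$. It is an isomorphism of Banach spaces, by Lemma~\ref{lem:K} and Definition~\ref{df:chart}. The implicit function theorem gives $(\hat u,\eta)$ in terms of $(t,\hat y,a,\nu)$. Fix a small $t>0$ and replace $z_i$ by $z_i/t$. This is the required family.

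By Lemma~\ref{lem:isotropic} the right side of \eqref{dS} is closed, so it has a primitive on a ball.
\end{proof}
Note that $S^\circ_\sigma$ is the generating function of opers on the three-punctured sphere itself.

\subsection{Opers on the sewn surface}
Set $y_i=0$ on the legs, and consider the following function of the variables on the internal half-edges:
\be\label{action}
\sum_\sigma S_\sigma(y;a,\nu_\sigma)-u\cdot y-\sum_{e=(i,\bar\imath)}\sum_{m>0}\frac{q_e^m}m(u_{i,m},u_{\bar\imath,m})\,.
\ee
Its critical points satisfy, for both halves of every edge,
\be\label{YF}
u_{i,m}=\frac{\partial S_\sigma}{\partial y_{i,m}}\,,\qquad m\,y_{i,m}=-q_e^m\,u_{\bar\imath,m}\,.
\ee
Eliminating $u$ gives a holomorphic fixed point equation for $y$, whose right side vanishes at $q=0$. It therefore has a unique small solution, holomorphic in $(q,a,\nu)$. The Taylor series of this solution is the unique formal solution.
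\begin{df}\label{df:f}
Let $f(q;a,\nu)$ be the critical value of \eqref{action}, and let
\be\label{Y}
\Ycal\doteq\sum_e\tfrac12(a_e,a_e)\log q_e+\sum_\sigma S^\circ_\sigma+f\,.
\ee
\end{df}
\begin{prop}\label{prop:gen}
For small $q$, the parameters $(a_e,\nu_\sigma)$ are coordinates on an open set of the opers on $\Sigma_q$ with the given exponents on the legs. On this set,
\be\label{NRS}
\tau_e=\frac{\partial\Ycal}{\partial a_e}\,,\qquad
\nu^*_\sigma=\frac{\partial\Ycal}{\partial\nu_\sigma}\,,\qquad
w^1_{i,0}+\tfrac12(\rho^\vee,\rho^\vee)=q_e\frac{\partial\Ycal}{\partial q_e}\,.
\ee
\end{prop}
\begin{proof}
At the critical point,
\[
\varphi_i(z)=a_e+\sum_{m>0}u_{i,m}z^m-\sum_{m>0}u_{\bar\imath,m}(q_e/z)^m=-\varphi_{\bar\imath}(q_e/z)\,.
\]
This is holomorphic on the whole tube $|q_e|/2<|z|<2$. As $ds_{\bar\imath}=-ds_i$, the two Miura connections differ by the constant gauge transformation $e^{\pi\ii\rho^\vee}$. So the opers of Proposition~\ref{prop:pants} glue to an oper on $\Sigma_q$. It has regular singularities at the legs, where $y_i=0$.

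The function $\theta$ is the same from both ends of a tube. Hence the Miura frames are related by
\[
\Psi_{\bar\imath}=\Psi_i\exp(a_e\log q_e+\pi\ii\rho^\vee)\,.
\]
Using $\Psi_{\bar\imath}$ on both sides, and remembering that $a_{\bar\imath}=-a_e$, eq.~\eqref{dS} gives
\[
\tau_e=a_e\log q_e+\frac{\partial}{\partial a_e}\sum_\sigma(S_\sigma^\circ+S_\sigma)\Big|_{y\ \mathrm{fixed}}\,.
\]
A critical value can be differentiated with the critical point held fixed, so this is $\partial\Ycal/\partial a_e$. The same argument gives $\nu^*_\sigma$. Likewise,
\[
q_e\frac{\partial\Ycal}{\partial q_e}=\tfrac12(a_e,a_e)+\sum_{m>0}(h_{i,-m},h_{i,m})=w^1_{i,0}+\tfrac12(\rho^\vee,\rho^\vee)\,.
\]

The family is an injective immersion, since its parameters can be read off from the monodromy. In genus $g$ with $n$ legs, its dimension is
\[
\ell(3g-3+n)+k(2g-2+n)=\sum_j\bigl[(2d_j-1)(g-1)+n(d_j-1)\bigr]\,.
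\]
By Riemann--Roch, this is the dimension of the space of opers.
\end{proof}

\section{M{\o}ller operators and graphs}
It remains to identify $f$ with the classical limit of \eqref{block}. In this section we set up the tool for this, following the strategy of \cite{HR}.

\subsection{The inverse M{\o}ller operator}
Let $F=\Bbbk[u]$, where the variables $u_J$ have positive integer \emph{grades} $|J|$, with finitely many of each grade. We identify a functional $\xi$ on $F$ with the series
\[
\xi(y)\doteq\xi(e^{u\cdot y/\hbar})\in\Bbbk[[y]]\,.
\]
\begin{df}
A series is \emph{semiclassical} if it equals $e^{S/\hbar}$, where $S$ has coefficients in $\CC[[\hbar]]$ and no constant term. Its \emph{phase} is $S|_{\hbar=0}$.
\end{df}
\begin{df}
A \emph{triangular system} is a totally ordered family of operators $\Hcal_I$ on $F$, with positive integer grades $|I|$, such that:
\begin{itemize}
\item $\Hcal_I$ is a normally ordered series of bounded degree in $u$ and $\hbar\,\partial/\partial u$, with coefficients in $\CC[[\hbar]]$;
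\item $\Hcal_I$ raises the grade by at most $|I|$;
\item if $K_{IJ}$ is the coefficient of $u_J$ in $\Hcal_I1$, then each block $(K_{IJ})_{|I|=|J|=n}$ is square and invertible modulo $\hbar$.
\end{itemize}
The \emph{symbol} $\Hcal_I^{\rm cl}(u,y)$ is obtained by replacing $\hbar\,\partial/\partial u$ with $y$ and setting $\hbar=0$.
\end{df}
\begin{df}
Take variables $x_I$ of grade $|I|$, and form the ordered product
\[
E(x)\doteq\Bigl(\prod_Ie^{x_I\Hcal_I/\hbar}\Bigr)1\in F[[x]]\,,
\]
with smaller indices on the left. The \emph{inverse M{\o}ller operator} is $(R^{-1}\xi)(x)\doteq\xi(E(x))$.
\end{df}
Thus $R^{-1}\xi$ records the values of $\xi$ on the ordered monomials $\Hcal_{I_1}\cdots\Hcal_{I_r}1$. The matrix $K$ is block triangular and invertible over $\CC[[\hbar]]$. We use $y_J=\sum_Ix_IK_{IJ}$ to identify series in $x$ with series in $y$. This respects the filtration by grade.

\begin{lemma}\label{lem:V}
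There is a series $V(y,u)$ with coefficients in $\CC[[\hbar]]$ such that
\be\label{Rinv}
R^{-1}={:}\exp\bigl(V(y,\hbar\,\partial/\partial y)/\hbar\bigr){:}\,,
\ee
where all derivatives are placed on the right. Every monomial of $V$ contains a $y$, has $y$-grade at least its $u$-grade, and is not of the form $y_Ju_{J'}$.
\end{lemma}
\begin{proof}
We claim that $\Phi\doteq\hbar\log E$ has no negative powers of $\hbar$. Each coefficient involves finitely many factors of the product, so we can add factors one at a time on the left. When the factor $I$ is added,
\[
\partial\Phi/\partial x_I=e^{-\Phi/\hbar}\,\Hcal_I\,e^{\Phi/\hbar}\,.
\]
Every derivative in $\Hcal_I$ comes with an $\hbar$, so the right side is a sum of products of derivatives of $\Phi$ with coefficients in $\CC[[\hbar]]$. The claim follows by induction on the power of $x_I$.

In each monomial of $E$, and hence of $\Phi$, the $x$-grade is at least the $u$-grade. Moreover, $\Phi$ vanishes at $x=0$, and its bilinear part is $\sum x_IK_{IJ}u_J=y\cdot u$. Put $V=\Phi-y\cdot u$. Equation \eqref{Rinv} follows from $\xi(g(u)e^{u\cdot y/\hbar})=g(\hbar\,\partial/\partial y)\xi(y)$.
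\end{proof}

\subsection{Graphical inversion}
\begin{df}
$\Gcal$ is the set of isomorphism classes of finite directed graphs with no directed cycles and with one labelled vertex, which has no incoming edges. For $\gamma\in\Gcal$, let $e(\gamma)$ count the edges and $v(\gamma)$ the unlabelled vertices.

To define $\vec\gamma(\xi)$, put $\xi$ at the labelled vertex and $V$ at the others. Each edge acts as $\sum_J\partial/\partial y_J\otimes\partial/\partial u_J$, with the first factor at its source and the second at its target. Then set $u=0$ and multiply.
\end{df}
\begin{prop}\label{prop:R}
The operator $R^{-1}$ is a bijection, and its inverse is
\be\label{R}
R=\sum_{\gamma\in\Gcal}\frac{(-1)^{v(\gamma)}\hbar^{e(\gamma)-v(\gamma)}}{|\Aut\gamma|}\,\vec\gamma\,.
\ee
\end{prop}
\begin{proof}
First we check that the sum makes sense. Consider a contribution to a monomial of grade $n$. Go through the vertices in an order compatible with the edges, keeping track of the total grade of the factors $y$ not yet differentiated. By Lemma~\ref{lem:V} this never decreases, and it ends at $n$. So only monomials of grade at most $n$ occur at the vertices, and at most $n$ unlabelled vertices have no incoming edge. Every other unlabelled vertex carries a monomial of degree at least $3$. Hence $3(v-n)\le2e+n$, that is,
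\[
v\le2(e-v)+4n\,.
\]
Thus $e-v$ is bounded below, and finitely many graphs contribute at each order in $\hbar$.

Now apply \eqref{Rinv} to the right side of \eqref{R}. By the product rule, this adds new vertices together with edges from old vertices to new ones. The result is a sum over pairs consisting of a graph $\gamma\in\Gcal$ and a set $B$ of its unlabelled sinks, with sign $(-1)^{v(\gamma)-|B|}$. If $\gamma$ has an unlabelled vertex, then following edges from it leads to an unlabelled sink. The sum over $B$ then vanishes, and only the identity survives.

So \eqref{R} is a right inverse. The operator $R^{-1}$ acts on the finite-dimensional quotients of $\Bbbk[[y]]$ by the terms of grade above $n$, so this inverse is two-sided.
\end{proof}

\begin{cor}\label{cor:WKB}
Both $R$ and $R^{-1}$ preserve semiclassical series. The phase of the result depends only on the phase of the argument.
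\end{cor}
\begin{proof}
For the argument $e^{S/\hbar}$, replace the labelled vertex by any number of source vertices carrying $S/\hbar$. A graph is acyclic if and only if its components are, and the weights are multiplicative. So the logarithm of the result is the sum over connected graphs. A connected graph with first Betti number $b$ carries the explicit factor $\hbar^{b-1}$. This proves the first claim for $R$, and shows that the new phase is the sum over trees evaluated at $\hbar=0$. For $R^{-1}$, use the graphs in which every edge goes from an $S$ to a $V$.
\end{proof}

\begin{lemma}\label{lem:HJ}
Let $\mathcal J$ be an initial segment of the index set. Suppose that $S\in\CC[[y]]$ has no constant term and satisfies
\be\label{HJ}
\Hcal^{\rm cl}_I(\partial S/\partial y,y)=0\qquad(I\in\mathcal J)\,.
\ee
Then the phase of $R^{-1}e^{S/\hbar}$ does not depend on the $x_I$ with $I\in\mathcal J$.
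\end{lemma}
\begin{proof}
Let $\xi=e^{S/\hbar}$ and $R^{-1}\xi=e^{T/\hbar}$. For $I\in\mathcal J$, eq.~\eqref{HJ} says that $\xi\circ\Hcal_I=\hbar\,b\,e^{S/\hbar}$, where $b(y)$ has coefficients in $\CC[[\hbar]]$. Apply Corollary~\ref{cor:WKB} to $S+\varepsilon(b-b(0))$ and differentiate at $\varepsilon=0$. This gives $R^{-1}(b\,e^{S/\hbar})=b'e^{T/\hbar}$, where $b'$ also has coefficients in $\CC[[\hbar]]$.

When all variables preceding $x_I$ vanish, $\hbar\,\partial E/\partial x_I=\Hcal_IE$. On that subspace, therefore, $\partial T/\partial x_I=\hbar\,b'$. So no monomial of $T|_{\hbar=0}$ has its smallest index in $\mathcal J$.
\end{proof}

\begin{rem}\label{rem:verma}
Proposition~\ref{prop:R} shows that the ordered monomials of a triangular system form a basis of $F$. By Lemma~\ref{lem:K}, this applies to the operators $W^j_{-m}$, $m\geq1$, on $F_{\pm a}$. These are therefore Verma modules, and their pairing is the Shapovalov form.
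\end{rem}

\section{The classical limit of conformal blocks}
\subsection{Three-point blocks}
Fix a sphere. Give $u_{1,m}$ grade $m$, and give $u_{2,m}$ and $u_{3,m}$ grade $d\,m$. We use indices $I=(i,j,m)$ with $m\ge1$, graded in the same way. Call $I$ \emph{free} if $i=1$ and $m\le d_j-2$. There are $k$ free indices. Order the indices so that the free ones come last.

For free $I$, put $\Hcal_I=W^j_{1,-m}$. Otherwise put $\Hcal_I=W^j[\phi_I]$, where $\phi_I$ has leading term $z_i^{d_j-1-m}$ at $P_i$. At the other two punctures, we require $\phi_I$ to vanish to order at least $1$ if the puncture is $P_1$, and at least $d_j-1$ otherwise. A $(1-d_j)$-differential has degree $2d_j-2$, so such $\phi_I$ exist. They span all the test differentials, since one vanishing to orders $1$, $d_j-1$, $d_j-1$ is zero.

Each $\Hcal_I$ is $W^j_{i,-m}$ plus modes that raise the grade by less than $|I|$. By Lemma~\ref{lem:K}, this is a triangular system. We must check that the Ward identities impose no further conditions on the free monomials.

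Let $F_D$ be the span of the vectors obtained from $1$ by modes of generators whose weights $d_j$ add up to at most $D$. Modes of a field of weight $n$ map $F_D$ to $F_{D+n}$. In the associated graded space, the modes of the generators commute, and those with $m\ge0$ act as zero. Hence $F_D$ is spanned by the ordered monomials in the $\Hcal_I$ with total weight at most $D$. Let
\[
\Ncal_D\doteq\sum_{j,\phi}W^j[\phi]\,F_{D-d_j}\,.
\]
\begin{lemma}\label{lem:comm}
If $\psi\in F_{D+1-d_j-d_{j'}}$, then $\bigl[W^j[\phi],W^{j'}[\phi']\bigr]\psi\in\Ncal_D$.
\end{lemma}
\begin{proof}
Let $\xi$ be any functional vanishing on $\Ncal_D$. Choose an affine coordinate $z$ in which the punctures are finite, and write $B_i(z)$ for the field of $B\in\Wcal$ on the $i$'th factor in this coordinate. We claim that, for $B$ of weight $n$ and $\psi'\in F_{D-n}$, the three series $\xi(B_i(z)\psi')$ are expansions of one rational function, with no finite poles except the $P_i$.

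For a derivative $A$ of a generator, this follows from the residue theorem and its converse. The function vanishes at infinity, so it equals $\xi(A^{\rm pol}(z)\psi')$, where $A^{\rm pol}=\sum_iA_i^-$ is the sum of the polar parts. Thus, on the left of a product inside $\xi$, the regular part $A_i^+$ can be replaced by $\sum_{i'\ne i}A_{i'}^-$. The latter commutes with fields on the $i$'th factor. For $B={:}AC{:}$, we get
\[
\xi(B_i(z)\psi')=\xi\bigl(A_i^+(z)C_i(z)\psi'+C_i(z)A^-_i(z)\psi'\bigr)=\xi\bigl(C_i(z)A^{\rm pol}(z)\psi'\bigr)\,.
\]
Here $A^{\rm pol}(z)\psi'$ is a vector-valued rational function independent of $i$. The claim follows by induction on the length of $B$.

Consider now the one-forms
\[
\omega_i=\phi'\,\bigl[W^j[\phi],W^{j'}_i(z)\bigr]\,dz=\sum_{r\ge0}\frac{\phi^{(r)}\phi'}{r!}\,\bigl(W^j_{(r)}W^{j'}\bigr)_i(z)\,dz\,.
\]
The fields on the right have weight less than $d_j+d_{j'}$. So the $\xi(\omega_i\psi)$ are expansions of one rational form, with poles at most at the punctures and at $z=\infty$. The first expression for $\omega_i$ does not depend on the affine coordinate, so there is no pole at $z=\infty$. The residues at the punctures therefore sum to zero. This says that $\xi$ annihilates the commutator applied to $\psi$.
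\end{proof}

\begin{prop}\label{prop:free}
The three-point blocks are precisely the functionals $\xi=R\iota$, where $\iota$ is an arbitrary series in the $k$ free variables.
\end{prop}
\begin{proof}
We need to show that $\bigcup_D\Ncal_D$ is the span $\Ncal$ of the ordered monomials containing a non-free index. Such a monomial begins with a non-free operator, which gives one inclusion.

For the other, assume that $\Ncal_{D-1}\subseteq\Ncal$. The space $\Ncal_D$ is spanned by vectors $\Hcal_I\psi'$, with $I$ not free and $\psi'$ an ordered monomial. If this product is not already ordered, then $\psi'=\Hcal_{I'}\psi$ with $I'<I$, so $I'$ is not free either. Write
\[
\Hcal_I\Hcal_{I'}\psi=\Hcal_{I'}\Hcal_I\psi+[\Hcal_I,\Hcal_{I'}]\psi\,.
\]
The commutator term is in $\Ncal_{D-1}$, by Lemma~\ref{lem:comm}. Reordering $\Hcal_I\psi$ changes it by a term of lower filtration. So the first term is an ordered monomial beginning with $\Hcal_{I'}$, plus an element of $\Ncal_{D-1}$.
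\end{proof}
We call $\iota$ the \emph{initial data} of $\xi$. It is the generating series of the values of $\xi$ on monomials in the $W^j_{1,-m}$ with $1\le m\le d_j-2$. This parametrization is familiar from \cite{BW,CPT}. What we need from it is that the block is recovered by the M{\o}ller operator.

\subsection{Exponentiation}
\begin{thm}\label{thm:exp}
For any $\g$ and $\Gamma$, suppose that the three-point blocks have semiclassical initial data. Then they are semiclassical, and
\[
\hbar\log Z\in\CC[[\hbar]][[q]]\,.
\]
Its value at $\hbar=0$ is the formal critical value of \eqref{action}, with the phases of the $\xi_\sigma$ in place of the $S_\sigma$.
\end{thm}
\begin{proof}
The $\xi_\sigma$ are semiclassical by Proposition~\ref{prop:free} and Corollary~\ref{cor:WKB}. Equation \eqref{block} can be written as
\[
Z=\exp\Bigl(-\hbar\sum_e\sum_{m>0}\frac{q_e^m}m\Bigl(\frac\partial{\partial y_{i,m}},\frac{\partial}{\partial y_{\bar\imath,m}}\Bigr)\Bigr)\prod_\sigma\xi_\sigma(y)\Big|_{y=0}\,.
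\]
By Wick's theorem, $\log Z$ is a sum over connected graphs, with a factor $\hbar$ for each edge and $\hbar^{-1}$ for each vertex. Every edge carries a positive power of some $q_e$, so each coefficient is a finite sum. The lowest power of $\hbar$ is $\hbar^{-1}$, and it comes from trees. The sum over trees is the critical value obtained by iterating \eqref{YF}.
\end{proof}

\subsection{The generating function of opers}
\begin{thm}\label{thm:NRS}
Let $\g$ be any simple Lie algebra, and choose a base oper and a chart for each sphere.
\begin{enumerate}
\item For all $(a,\nu)$ near the base values, there are semiclassical three-point blocks with phase $S_\sigma(\,\cdot\,;a,\nu)$. They are constructed from the sphere and its chart, independently of $\Gamma$.
\item For any blocks with these phases, the coefficientwise limit $\lim_{\hbar\to0}\hbar\log Z$ exists. It converges near $q=0$, and its sum is the holomorphic function $f(q;a,\nu)$ of Definition~\ref{df:f}.
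\item For small $q$, the function
\[
\Ycal=\sum_e\tfrac12(a_e,a_e)\log q_e+\sum_\sigma S^\circ_\sigma+\lim_{\hbar\to0}\hbar\log Z
\]
generates the variety of opers on $\Sigma_q$: the equations \eqref{NRS} hold on an open subset of it.
\end{enumerate}
\end{thm}
\begin{proof}
The Miura fields of Proposition~\ref{prop:pants} come from a single oper on the pair of pants. By the residue theorem they satisfy $\Hcal^{\rm cl}_I(u,y)=0$ for all non-free $I$. Since $u=\partial S_\sigma/\partial y$, the Taylor series of $S_\sigma$ satisfies \eqref{HJ} for these indices.

Let $\iota$ be obtained from $R^{-1}e^{S_\sigma/\hbar}$ by setting the non-free variables to zero. By Lemma~\ref{lem:HJ}, this does not change the phase. By Corollary~\ref{cor:WKB}, $R\iota$ is semiclassical and has the same phase as $RR^{-1}e^{S_\sigma/\hbar}$, namely $S_\sigma$. It is a three-point block by Proposition~\ref{prop:free}. This proves the first statement.

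Any semiclassical block has semiclassical initial data, by Corollary~\ref{cor:WKB}. Theorem~\ref{thm:exp} therefore identifies the limit with the formal critical value of \eqref{action}, which is the Taylor series of $f$. The last statement is now Proposition~\ref{prop:gen}.
\end{proof}
\begin{rem}
For $k>0$, some choice of three-point blocks is unavoidable. The phase $S_\sigma$ depends only on the functions $(a,\nu)$, that is, on a polarization of $X_\sigma$. This is the classical counterpart of choosing a basis of blocks by diagonalizing commuting operators, as in \cite{CPT}.
\end{rem}
\begin{exa}
For $\mathfrak{sl}_2$ there are no free variables, so the normalized three-point block is unique. At $y=0$ we have $w^1_{i,-1}=(a_i+\rho^\vee,u_{i,1})$. With $\delta=\frac12(a_e,a_e)-\frac12(\rho^\vee,\rho^\vee)$, an edge joining two spheres contributes
\[
-q_e\,(u_{i,1},u_{\bar\imath,1})=q_e\,\frac{w^1_{i,-1}\,w^1_{\bar\imath,-1}}{2\delta}
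\]
to $f$ at first order. This is the familiar first coefficient of the classical Virasoro block.
\end{exa}

\section{Minimal punctures}
Now let $\g=\mathfrak{sl}_N$. Take a sphere with generic punctures at $0$ and $\infty$, with coordinates $z_1=z$ and $z_2=1/z$, and a minimal puncture at $z=1$. Fix $\kappa\notin\ZZ$. Define fields $U^r$ by
\be\label{Miura}
{:}\prod_{b=1}^N\Bigl(Q\partial_z+h^b(z)+\frac{\kappa}{N(z-1)}\Bigr){:}=\sum_{r=0}^NU^r(z)\,(Q\partial_z)^{N-r}\,,\qquad Q=1-\hbar\,.
\ee
Here the $h^b$ are the diagonal entries of $h$, and $b=1$ is on the left. For $\kappa=0$, the fields $U^2,\dots,U^N$ are the Fateev--Lukyanov generators of $\Wcal$ \cite{FLu}. In general, they differ from these by fields of lower weight with rational coefficients.

\begin{df}
The \emph{semi-degenerate module} is the irreducible $\Wcal$-module with highest weight $h^b_0=\kappa(\delta^{b1}-1/N)$. An oper has a \emph{minimal singularity} at $z=1$ if its classical coefficients $U^r$ have at most simple poles there.
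\end{df}
The standard vertex of the AGT correspondence \cite{Wyl,FL} is the normalized three-point block with the highest weight vector of this module inserted at $z=1$. We regard it as a functional $\xi$ on $F_{a_1}\otimes F_{a_2}$. Sewing such spheres into a chain or a cycle gives the blocks of the linear and circular $SU(N)$ quivers.

In $X_\sigma$ we now frame only $0$ and $\infty$, and fix the conjugacy class at $1$. The opers on this sphere are generalized hypergeometric equations. We assume that the exponents are generic, so that their monodromy is irreducible. Then $X_\sigma$ has dimension $4\ell$, and a chart consists of the $a_i$ and $\tau_i$ alone.

\begin{thm}\label{thm:minimal}
For every $N$ and every chain or cycle of semi-degenerate vertices, the coefficientwise limit $f=\lim_{\hbar\to0}\hbar\log Z$ exists and converges near $q=0$. For any charts, the function \eqref{Y} generates the variety of opers with the corresponding minimal singularities, in the sense of \eqref{NRS}.
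\end{thm}
\begin{proof}
Three steps of the previous argument need to be adapted.

\emph{Ward identities.} On the highest weight vector at $z=1$, only the first factor in \eqref{Miura} has a pole, and this factor is never differentiated. So $(z-1)U^r(z)$ is regular there. Hence $\xi$ annihilates the images of
\be\label{minWard}
(\Res_0+\Res_\infty)\,z^n(z-1)U^r(z)\,dz\qquad(2\le r\le N,\ n\in\ZZ)\,.
\ee
Grade both Fock modules by level. For $n\le r-2$, this operator raises the level at $0$ by at most $m=r-1-n$ and does not raise it at $\infty$. For $n\ge r-1$, it raises the level at $\infty$ by at most $m=n+2-r$ and does not raise it at $0$. In each case its leading part is a nonzero multiple of the mode $-m$ of the weight $r$ generator, plus modes of fields built from lower generators. The diagonal blocks of $K$ are thus invertible triangular matrices times $K_{a_i}(-m)$. So \eqref{minWard} is a triangular system with no free indices, and $\xi=R1$.

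\emph{The classical family.} The symbols of \eqref{minWard} vanish precisely when the Laurent series of $(z-1)U^r$, computed from the two Miura fields, agree. These equations replace \eqref{classWard}. After the substitution $h_m=t^m\hat h_m$, multiply each equation of grade $m$ by $t^m$. It then reduces to its leading part, up to a bounded holomorphic term of order $t$. The derivative at $t=0$ is given by the blocks just described, which satisfy the estimate of Lemma~\ref{lem:K} by the same use of Cramer's rule. So the proof of Proposition~\ref{prop:pants} gives a family of opers with a minimal singularity.

\emph{The symplectic form.} We need to check that $z=1$ contributes nothing in Lemma~\ref{lem:isotropic}. We can compute in $\mathfrak{gl}_N$, since the trace of the connection is fixed. In companion form the connection has a simple pole, whose residue has first row $(\kappa,*,\dots,*)$ and no other nonzero entries. A constant element of $N_+$ conjugates this to $\kappa E_{11}$, and switching it on contributes nothing, as before. Since $\kappa\notin\ZZ$, a holomorphic gauge transformation $1+O(z-1)$ then leads to the fixed connection $\kappa E_{11}\,dz/(z-1)$. Switch this on in an annulus of radius $\varepsilon$. There $\delta A$ is bounded, so the contribution is $O(\varepsilon^2)$. It is independent of $\varepsilon$, so it is zero.

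We therefore have functions $S_\sigma^\circ$ and $S_\sigma$ satisfying \eqref{dS}. By Lemma~\ref{lem:HJ}, $R^{-1}e^{S_\sigma/\hbar}$ has phase zero, so $\xi=R1$ has phase $S_\sigma$. The proofs of Theorem~\ref{thm:exp} and Proposition~\ref{prop:gen} now apply. For the dimension count, note that each of $U^2,\dots,U^N$ has one accessory parameter per edge, both on the sphere and on the torus.
\end{proof}
\begin{rem}
By the AGT relation \cite{FL}, these blocks are the instanton partition functions with $\epsilon_1=1$ and $\epsilon_2=-\hbar$, up to an elementary factor independent of the $a_e$. So $f$ is the instanton part of the twisted superpotential, up to sign and the corresponding elementary term. A change of chart adds an arbitrary function of the exponents to $S^\circ_\sigma$. Requiring the $q$-independent term of $\Ycal$ to be the one-loop superpotential therefore amounts to a normalization of the twists. For explicit normalizations in low rank, see \cite{NRS,HK,JN}.
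\end{rem}

\section{Conclusions}
We have identified the classical conformal blocks of $\Wcal(\g)$ with generating functions of opers, for all simple $\g$ and all sewing graphs. The nonlinearity of $\Wcal$ is absorbed into the single series $V$, whose explicit form is never needed. The same graphs also determine all higher orders in $\hbar$.

The results are local near a maximal degeneration, and they assume \eqref{nonres}. We have proved convergence of the classical block, but we make no claim about convergence of $Z$ at $\hbar\ne0$. For results of that kind on quivers and on Virasoro blocks, see \cite{LF,BGKRX}. For $k>0$, a chart fixes the phase of the three-point block and leaves its quantum corrections free. It would be interesting to know whether these can be chosen so that $Z$ converges.

\begin{thebibliography}{BGKRX26}
\small
\bibitem[AGT10]{AGT} L.~F. Alday, D.~Gaiotto and Y.~Tachikawa, \emph{Liouville correlation functions from four-dimensional gauge theories}, Lett. Math. Phys. 91 (2010).
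\bibitem[BD05]{BD} A.~Beilinson and V.~Drinfeld, \emph{Opers}, arXiv:math/0501398.
\bibitem[BDK20]{BDK} M.~Be\c{s}ken, S.~Datta and P.~Kraus, \emph{Semi-classical Virasoro blocks: proof of exponentiation}, JHEP (2020), arXiv:1910.04169.
\bibitem[BGKRX26]{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes and Y.~Xie, \emph{Virasoro conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540.
\bibitem[BW94]{BW} P.~Bowcock and G.~M.~T. Watts, \emph{Null vectors, 3-point and 4-point functions in conformal field theory}, Theor. Math. Phys. 98 (1994).
\bibitem[CPT20]{CPT} I.~Coman, E.~Pomoni and J.~Teschner, \emph{Toda conformal blocks, quantum groups, and flat connections}, Commun. Math. Phys. 375 (2020).
\bibitem[DGP24]{DGP} H.~Desiraju, P.~Ghosal and A.~Prokhorov, \emph{Proof of Zamolodchikov conjecture for semi-classical conformal blocks on the torus}, arXiv:2407.05839.
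\bibitem[DS85]{DS} V.~Drinfeld and V.~Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. 30 (1985).
\bibitem[FBZ04]{FBZ} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., AMS, 2004.
\bibitem[FF96]{FF} B.~Feigin and E.~Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996.
\bibitem[FL88]{FLu} V.~A. Fateev and S.~L. Lukyanov, \emph{The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry}, Int. J. Mod. Phys. A 3 (1988).
\bibitem[FL12]{FL} V.~A. Fateev and A.~V. Litvinov, \emph{Integrable structure, W-symmetry and AGT relation}, JHEP (2012), arXiv:1111.4042.
\bibitem[Gam14]{Gam} N.~L. Gammelgaard, \emph{A universal formula for deformation quantization on K\"ahler manifolds}, Adv. Math. 259 (2014).
\bibitem[GH26]{GH} M.~Gerbershagen and J.~Hollweck, \emph{Exponentiation of higher-point and higher-genus Virasoro conformal blocks in the semiclassical limit}, arXiv:2606.18345.
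\bibitem[GT24]{GT} D.~Gaiotto and J.~Teschner, \emph{Quantum analytic Langlands correspondence}, arXiv:2402.00494.
\bibitem[HK18]{HK} L.~Hollands and O.~Kidwai, \emph{Higher length-twist coordinates, generalized Heun's opers, and twisted superpotentials}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[HR20]{HR} E.~Hawkins and K.~Rejzner, \emph{The star product in interacting quantum field theory}, Lett. Math. Phys. 110 (2020).
\bibitem[Jef94]{Jef} L.~C. Jeffrey, \emph{Extended moduli spaces of flat connections on Riemann surfaces}, Math. Ann. 298 (1994).
\bibitem[JN20]{JN} S.~Jeong and N.~Nekrasov, \emph{Opers, surface defects, and Yang--Yang functional}, Adv. Theor. Math. Phys. 24 (2020).
\bibitem[LF26]{LF} B.~Le Floch, \emph{Convergence of Nekrasov instanton sum for unitary quivers}, arXiv:2606.31953.
\bibitem[LN21]{LN} O.~Lisovyy and A.~Naidiuk, \emph{Accessory parameters in confluent Heun equations and classical irregular conformal blocks}, arXiv:2101.05715.
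\bibitem[Men22]{Men} P.~Menotti, \emph{Convergence of classical conformal blocks}, 2022.
\bibitem[NRS11]{NRS} N.~Nekrasov, A.~Rosly and S.~Shatashvili, \emph{Darboux coordinates, Yang--Yang functional, and gauge theory}, Nucl. Phys. B Proc. Suppl. 216 (2011).
\bibitem[NS09]{NS} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.
\bibitem[Tes17]{Tes} J.~Teschner, \emph{Classical conformal blocks and isomonodromic deformations}, arXiv:1707.07968.
\bibitem[Wyl09]{Wyl} N.~Wyllard, \emph{$A_{N-1}$ conformal Toda field theory correlation functions from conformal $\mathcal N=2$ $SU(N)$ quiver gauge theories}, JHEP (2009), arXiv:0907.2189.
\bibitem[Zam86]{Zam} Al.~B. Zamolodchikov, \emph{Two-dimensional conformal symmetry and critical four-spin correlation functions in the Ashkin--Teller model}, Sov. Phys. JETP 63 (1986).
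\end{thebibliography}
\end{document}
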